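# Canonical dimension of Severi–Brauer varieties of index $2p$, $3p$ and $6p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Colliot-Thélène, Karpenko and Merkurjev conjectured a formula for the canonical dimension of a Severi–Brauer variety. It was known for prime power index and for index $6$. In characteristic zero we prove it for all algebras of squarefree index $2p$, $3p$ or $6p$. More generally, we prove it when the period and the index both equal $2q$, $3q$ or $6q$ for a prime power $q$. This determines the canonical dimension of $\mathrm{PGL}_n$ for these $n$.

## 1. Introduction

The *canonical dimension* $\operatorname{cd}X$ of a smooth projective $k$-variety $X$ is the least dimension of the image of a rational map $X\dashrightarrow X$. It depends only on the class of fields over which $X$ has a point [KM, Cor. 4.6]. For a central simple algebra $A$, put $\operatorname{cd}A=\operatorname{cd}\mathrm{SB}(A)$. Then $\operatorname{cd}\mathrm{PGL}_n$ is the maximum of $\operatorname{cd}A$ over algebras of degree $n$ over extensions of $k$.

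If $n=q_1\cdots q_r$, where the $q_i$ are powers of distinct primes, put
$$\delta(n)=\sum_i(q_i-1).$$
Primary decomposition gives $\operatorname{cd}A\le\delta(\operatorname{ind}A)$.

**Conjecture** (Colliot-Thélène–Karpenko–Merkurjev [CKM, §1]). $\operatorname{cd}A=\delta(\operatorname{ind}A)$.

The conjecture governs the essential dimension of gerbes [BRV] and of moduli stacks of vector bundles [BDH].

### Previous results

For prime power index the conjecture is Karpenko's incompressibility theorem; see [Ka] and [BeR, Thm. 11.4]. This gives the general lower bound $\max_i(q_i-1)$, which is the most that can be obtained from the canonical $p$-dimensions. Index $6$ in characteristic zero was settled in [CKM], using the classification of rational surfaces. To my knowledge no other index has been settled, even for generic algebras.

### New results

Define
$$c(1)=0,\qquad c(2)=1,\qquad c(3)=c(4)=2,\qquad c(m)=3\quad(m\ge5).$$

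**Theorem A.** *Let $W$ be a smooth projective geometrically rationally connected variety over a field $k$ of characteristic zero. Suppose that $k(W)$ splits a class in $\operatorname{Br}k$ of order $qm$, where $q$ is a power of a prime $p$ and $p\nmid m$. Then*
$$\dim W\ge q-1+c(m).$$

**Theorem B.** *Let $\operatorname{char}k=0$, and let $n$ be $2q$, $3q$ or $6q$ for a prime power $q$.*

1. *Every central simple $k$-algebra $A$ of period and index $n$ has $\operatorname{cd}A=\delta(n)$.*
2. *$\operatorname{cd}\mathrm{PGL}_n=\delta(n)$.*
3. *The Heisenberg group $H_n$ of unitriangular $3\times3$ matrices over $\mathbb Z/n$ has $\operatorname{ed}_{\mathbb C}H_n=\delta(n)+1$.*

Period and index agree when the index is squarefree, and they always agree over number fields. So the conjecture holds for every algebra of index $10,14,15,21,22,26,30,\dots$ in characteristic zero. Theorem A also shows that if period equals index and this number is not a prime power, then $\operatorname{cd}A$ is strictly larger than $\max_i(q_i-1)$.

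A separate argument works in positive characteristic too.

**Theorem C.** *Let $n=qm$, where $q$ is a prime power coprime to $m$ and $\operatorname{char}k\nmid m$. Let $\Omega(m)$ be the number of prime factors of $m$, counted with multiplicity. Then*
$$\operatorname{cd}\mathrm{PGL}_n\ge q-1+\Omega(m).$$
*In particular, $\operatorname{cd}\mathrm{PGL}_n-\max_i(q_i-1)$ is unbounded. Also $\operatorname{cd}\mathrm{PGL}_{2q}=q$ for odd $q$ in every characteristic other than $2$.*

I do not prove the whole conjecture. The only $n\le34$ for which $\operatorname{cd}\mathrm{PGL}_n$ remains undetermined in characteristic zero are $20$ and $28$. Algebras of index $12$ and period $6$ are also not covered.

### Method and credit

A related phenomenon appears in Scavia's counterexample to Duncan's conjecture [Sc]. He studies the twists of a del Pezzo surface one prime at a time. He then shows that the commuting factor $C_2$ in $(C_7\rtimes C_3)\times C_2$ forces a dimension that no Sylow subgroup detects. Our results show a similar effect, that a commuting factor of coprime order costs extra dimensions, for the primary components of a Brauer class. Theorem C is the most direct analogue. No result of [Sc] is needed in the proofs.

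For Theorem A we write $\dim W=\varepsilon(W)+e(W)$, using the Euler characteristic invariants of Esnault–Levine–Wittenberg [ELW] and Kollár [Ko]. The $p$-part of the class forces $\varepsilon\ge q-1$. The prime-to-$p$ part makes the canonical class of a Fano model divisible, as in the second proof in [CKM], and this forces $e\ge c(m)$. The difficulty is that the Fano model is singular. Section 3 deals with this.

### Conventions

Varieties are integral. In §§2–4 the characteristic is zero and a prime $p$ is fixed. Congruences between integers are modulo $p$.

We use the minimal model program (MMP) with scaling [BCHM], which is valid over non-closed fields of characteristic zero [Pr], [LM]. For a smooth projective variety, it terminates when run over a birational base. It ends with a Mori fibre space if the variety is geometrically uniruled. We also use the negativity lemma and the rationality of terminal singularities [KoM].

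Kawamata–Viehweg vanishing [KMM, §1-2] is used in two forms, for a projective morphism $f$ with source $Y$.

* If $Y$ is smooth and $\Theta$ is an $f$-ample $\mathbb R$-divisor whose fractional part has simple normal crossing (snc) support, then $R^if_*\mathcal O(K_Y+\lceil\Theta\rceil)=0$ for $i>0$.
* If $(Y,\Delta)$ is klt and $D$ is a $\mathbb Q$-Cartier Weil divisor with $D-K_Y-\Delta$ relatively nef and big, then $R^if_*\mathcal O(D)=0$ for $i>0$.

## 2. Euler characteristics modulo $p$

Let $Y$ be a projective $k$-scheme. Call a closed subset $T\subset Y$ *negligible* if $\chi_k(\mathcal F)\equiv0$ for every coherent sheaf $\mathcal F$ supported on $T$. Call a point of $Y$ *essential* if its closure is not negligible but every proper closed subset of its closure is.

The Grothendieck group of sheaves supported on $T$ is generated by the structure sheaves of subvarieties of $T$. Together with the Leray spectral sequence and the localization sequence, this gives the following facts.

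* A finite union of negligible sets is negligible.
* A closed set is negligible if and only if it contains no essential point.
* The preimage of a negligible set under a projective morphism is negligible.
* Two classes in $G_0(Y)$ that agree outside a negligible set have congruent Euler characteristics.

We also use the following standard fact. For line bundles $L_0,\dots,L_r$ on a projective variety,
$$[L_0]\prod_{i=1}^r(1-[L_i])\ \text{ is a combination of sheaves supported in codimension}\ge r.\tag{1}$$

Let $\varepsilon(Y)$ be the least dimension of a non-negligible closed subset, or $\infty$ if there is none. For a smooth projective variety $W$ put
$$e(W)=\dim W-\varepsilon(W).$$
If $\chi(\mathcal O_W)=1$, then $e(W)\ge0$.

**Lemma 2.1.** *Let $f:Y\to Z$ be a morphism of projective $k$-schemes, and let $z\in Z$ be an essential point with closure $V$. Suppose that a closed subset $T\subset Y_z$ is not negligible over $k(z)$. Then its closure $\overline T\subset Y$, which has dimension $\dim T+\dim V$, is not negligible over $k$.*

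*Proof.* We may assume that $T$ is integral with $\chi_{k(z)}(\mathcal O_T)\not\equiv0$. The class $Rf_*\mathcal O_{\overline T}\in G_0(V)$ has rank $\chi_{k(z)}(\mathcal O_T)$. Proper closed subsets of $V$ are negligible, so $\chi(\mathcal O_V)\not\equiv0$ and
$$\chi_k(\mathcal O_{\overline T})\equiv\chi_{k(z)}(\mathcal O_T)\,\chi_k(\mathcal O_V)\not\equiv0.\qquad\square$$

**Lemma 2.2.** *Let $W$ and $Z$ be smooth projective varieties.*

1. *If $W\to Z$ is surjective with generic fibre $W_\eta$, then $e(W)\ge e(Z)+e(W_\eta)$. Here $e(W_\eta)$ is computed over $k(Z)$.*
2. *$e(W)$ and $\varepsilon(W)$ are birational invariants.*
3. *If $W$ is geometrically integral and $k'/k$ is finite of degree prime to $p$, then $e(W_{k'})\le e(W)$.*

*Proof.* (1) We must show that $\varepsilon(W)\le\varepsilon(Z)+\varepsilon(W_\eta)$, and we may assume the right side is finite. Choose an essential point $z\in Z$ whose closure has dimension $\varepsilon(Z)$. Choose a subvariety of $W_\eta$ of dimension $\varepsilon(W_\eta)$ with $\chi(\mathcal O)\not\equiv0$.

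A regular system of parameters of $\mathcal O_{Z,z}$ joins $\eta$ to $z$ by a chain of discrete valuation rings. Successive flat limits give a subscheme of $W_z$ with the same dimension and Euler characteristic. Now apply Lemma 2.1.

(2) For a birational morphism $W\to Z$, part (1) gives $\varepsilon(W)\le\varepsilon(Z)$. The reverse inequality holds because the image of a non-negligible set is non-negligible.

(3) Pushing forward from $W_{k'}$ to $W$ multiplies Euler characteristics by $[k':k]$. $\square$

**Lemma 2.3.** *Let $W$ be a smooth projective variety. Suppose that $k(W)$ splits a central simple algebra $A$ whose period is divisible by a power $q$ of $p$. Then $\varepsilon(W)\ge q-1$.*

*Proof.* Some smooth projective model of $W$ maps to $X=\mathrm{SB}(A)$. So it suffices to show that $\varepsilon(X)\ge q-1$.

Let $d=\deg A$. The dual $J$ of the tautological bundle on $X$ has $J_{\bar k}\cong\mathcal O(1)^{d}$, and it carries an action of $A$ or of its opposite. For a coherent sheaf $\mathcal F$, the space $H^i(X,\mathcal F\otimes J^{\otimes t})$ is therefore a module over $A^{\otimes t}$ or its opposite. Its dimension is $d^th^i(\mathcal F_{\bar k}(t))$, and this must be divisible by $d^t\operatorname{ind}(A^{\otimes t})$.

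Hence the Hilbert polynomial $P(t)=\chi(\mathcal F_{\bar k}(t))$ satisfies $P(t)\equiv0$ for $0<t<q$. If $\dim\operatorname{Supp}\mathcal F<q-1$, then
$$\sum_{t=0}^{q-1}(-1)^t\binom{q-1}{t}P(t)=0.$$
Thus $\chi(\mathcal F)=P(0)\equiv0$. $\square$

## 3. The minimal model program when $e\le2$

For a Weil divisor $D$ on a normal projective variety $Y$, let $T_D$ be the closed set where $D$ is not Cartier. Call $Y$ *good* if every $T_D$ is negligible. Smooth varieties are good.

The next result is an analogue modulo $p$ of the fact that the MMP for surfaces preserves smoothness.

**Proposition 3.1.** *Let $Y$ be a good, projective, $\mathbb Q$-factorial terminal variety whose resolutions have $e\le2$. Let $Y\dashrightarrow Y^+$ be the divisorial contraction or the flip of a $K_Y$-negative extremal ray. Then $Y^+$ is good.*

Let $f:Y\to Z$ be the contraction of the ray, and put $C=f(\operatorname{Exc}f)$.

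**Lemma 3.2.** *If an essential point $z$ of $Z$ lies in $C$, then $f$ is divisorial and $\mathcal O_{Z,z}$ is factorial.*

*Proof.* **Step 1: a divisor over $z$.** We use the tie-breaking method of Kawamata and Shokurov.

Choose a projective log resolution $\pi:W\to Y$ and put $g=f\pi$. We can arrange that:

* the ideal of $\overline{\{z\}}$ generates an invertible ideal $\mathcal O_W(-G)$;
* there is an effective divisor $G'$ with $-G'$ ample over $Z$;
* $G+G'+\operatorname{Exc}\pi$ has snc support.

For the second condition, recall that a projective birational morphism to $Z$ is the blow-up of an ideal. The condition persists under the further blow-ups needed for the third.

Base change to $S=\operatorname{Spec}\mathcal O_{Z,z}$, keeping the notation, and put $\kappa=k(z)$. Let $E_i$ be the components of the snc divisor, and write
$$K_W=\pi^*K_Y+\sum a_iE_i.$$
Since $Y$ is terminal, $a_i>0$ if $E_i$ is $\pi$-exceptional. Otherwise $a_i=0$.

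The divisor $-G$ is $g$-nef. Add a small multiple of $G'$ to $G$ and perturb. This gives an $\mathbb R$-divisor $N=\sum\nu_iE_i$, as close to $G$ as we wish, such that $-N$ is $g$-ample and the $\nu_i$ are positive and linearly independent over $\mathbb Q$. The minimum
$$\lambda_0=\min_i\frac{a_i+1}{\nu_i}$$
is attained at exactly one component. Call it $E$, with coefficients $a$ and $\nu$. For $N$ close enough to $G$, it is a component of $G$. So $E$ is a projective variety over $\kappa$.

**Step 2: line bundles on $E$.** For a Weil divisor $D$ on $Y$ and $\lambda>0$, put
$$M(D,\lambda)=\Big\lceil\pi^*D+\sum(a_i-\lambda\nu_i)E_i\Big\rceil=K_W+\big\lceil\pi^*(D-K_Y)-\lambda N\big\rceil.$$
By vanishing, $\mathcal O(M(D,\lambda))$ has no higher direct images under $\pi$. If $D-K_Y$ is $f$-nef, it has none under $g$ either.

For $\lambda<\lambda_0$ we have $a_i-\lambda\nu_i>-1$ for all $i$. Thus $M(D,\lambda)\ge\lfloor\pi^*D\rfloor$, with equality along divisors that are not $\pi$-exceptional. Therefore
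$$R\pi_*\mathcal O(M(D,\lambda))=\mathcal O_Y(D)\qquad(0<\lambda<\lambda_0).\tag{2}$$

Whenever $\operatorname{ord}_E\pi^*D+a-\lambda\nu$ is an integer, define
$$L(D,\lambda)=\mathcal O_W(M(D,\lambda)+E)|_E.$$
In this case $\lambda\nu_i$ is irrational for every $E_i\ne E$. So for $\lambda'$ slightly smaller than $\lambda$ there is an exact sequence
$$0\to\mathcal O(M(D,\lambda))\to\mathcal O(M(D,\lambda'))\to L(D,\lambda)\to0.$$
By (2),
$$\chi_\kappa(L(D,\lambda))=0\qquad\text{if }\lambda<\lambda_0.\tag{3}$$

The bundle $L(D,\lambda_0)$ is defined when $\operatorname{ord}_E\pi^*D\in\mathbb Z$. In that case put $\varphi(D)=\chi_\kappa(L(D,\lambda_0))$. The sheaf $\pi_*\mathcal O(M(D,\lambda_0))$ is the subsheaf $\mathcal O(D)'\subset\mathcal O(D)$ of sections $s$ with $\operatorname{ord}_E\pi^*(D+\operatorname{div}s)>0$. Consequently
$$\varphi(D)=\dim_\kappa H^0(Y,\mathcal O(D))/H^0(Y,\mathcal O(D)')\tag{4}$$
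whenever $\mathcal O(D)$ and $\mathcal O(D)'$ have no higher direct images under $f$. In particular, (4) holds when $D-K_Y$ is $f$-nef. For $D=0$ it gives
$$\varphi(0)=\dim_\kappa\mathcal O_{Z,z}/\mathfrak m_z=1.$$

If $-D$ is $f$-ample, the right side of (4) is zero. Indeed, $Y_z$ is connected of positive dimension, so it is covered by curves on which $D$ is negative. Every effective divisor linearly equivalent to $D$ thus contains $Y_z$, and hence contains $\pi(E)$.

**Step 3: a congruence.** Since $Y$ is good, Lemma 2.1 shows that $T_D\cap Y_z$ is negligible over $\kappa$. So is its preimage in $E$. But $E$ is not negligible, because $\varphi(0)=1$. Hence every $D$ is Cartier at the generic point of $\pi(E)$. It follows that $a\in\mathbb Z$ and that $\varphi(D)$ is always defined. Step 2 now gives $\varphi(K_Y)=0$.

By Lemma 2.1 and the hypothesis $e\le2$, every closed subset of codimension at least $2$ in $E$ is negligible over $\kappa$. By (1), line bundles on $E$ therefore satisfy
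$$\chi(L_0)+\chi(L_3)\equiv\chi(L_1)+\chi(L_2)\tag{5}$$
whenever $L_0\otimes L_3\cong L_1\otimes L_2$ outside a negligible set.

Outside $\pi^{-1}(T_D)$ we have $M(D,\lambda)=M(0,\lambda)+\pi^*D$. So (5) gives
$$\varphi(D+D')+\varphi(0)\equiv\varphi(D)+\varphi(D').\tag{6}$$

**Step 4: $E$ is not $\pi$-exceptional.** Suppose that $a>0$, and put $\lambda_1=a/\nu$. Then $0<\lambda_1<\lambda_0$. Outside the preimage of $T_{K_Y}$,
$$L(0,\lambda_0)\otimes L(K_Y,\lambda_1)\cong L(K_Y,\lambda_0)\otimes L(0,\lambda_1).$$
By (3) and Step 3, the four Euler characteristics are $1,0,0,0$. This contradicts (5).

Thus $a=0$, and $E_Y=\pi(E)$ is a divisor contained in $Y_z$. So $f$ is divisorial with exceptional divisor $E_Y$. In particular $Z$ is $\mathbb Q$-factorial and $-E_Y$ is $f$-ample.

**Step 5: factoriality.** We now have $\mathcal O(D)'=\mathcal O(D-E_Y)$. Define an additive function $t$ with rational values by
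$$D=f^*f_*D+t(D)E_Y.$$
Then $t(E_Y)=1$ and $t(K_Y)>0$.

The negativity lemma gives $N\ge\pi^*\pi_*N\ge\nu\,\pi^*E_Y$. Since $\lambda_0=1/\nu$, we obtain
$$\pi^*E_Y\le\lambda_0N\le\sum(a_i+1)E_i.$$
So $(Y,E_Y)$ is log canonical over $S$, and $(Y,\theta E_Y)$ is klt for $0\le\theta<1$.

Take $\theta$ so close to $1$ that $t(K_Y)+\theta>1$. Vanishing then gives $R^if_*\mathcal O(D)=0$ for $i>0$ whenever $t(D)\le1$. Hence (4) holds for all such $D$. If $t(D)>0$, then $-D$ is $f$-ample, so
$$\varphi(D)=0\qquad\text{if }0<t(D)\le1.\tag{7}$$

Suppose that some $t(D)$ is not an integer. Then an integral combination $D_1$ of $D$ and $E_Y$ has $t(D_1)=1/b$ for an integer $b\ge2$. By (7), $\varphi(D_1)=\varphi(2D_1)=0$. This contradicts (6), since $\varphi(0)=1$. So $t$ is integer-valued.

Let $B$ be a Weil divisor on $S$. Then $D=f^*B$ is integral, and (6) and (7) give
$$\varphi(D)\equiv\varphi(D+E_Y)+\varphi(0)-\varphi(E_Y)=1.$$
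By (4), there is an effective divisor $B'\sim B$ on $S$ such that $f^*B'$ does not contain $E_Y$. But a nonzero effective $\mathbb Q$-Cartier divisor on $S$ passes through $z$, so its pullback contains $E_Y$. Hence $B'=0$, and $B$ is principal. $\square$

*Proof of Proposition 3.1.* Every Weil divisor on $Y^+$ is the transform of a Weil divisor $D$ on $Y$. Put $T=f(T_D)\cup C$.

Any essential point $z\in T$ lies in $C$. Otherwise $Y_z=\operatorname{Spec}k(z)$ would lie in $T_D$, and Lemma 2.1 would make $T_D$ non-negligible.

If $f$ is small, Lemma 3.2 shows that $T$ contains no essential point. So $T$ and its preimage in $Y^+$ are negligible. The transform of $D$ is Cartier outside this preimage.

If $f$ is divisorial, then $f_*D$ is Cartier outside $T$. By Lemma 3.2 it is also Cartier at every essential point in $C$. Its non-Cartier locus therefore contains no essential point, and so is negligible. $\square$

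**Proposition 3.3.** *Let $F$ be a geometrically integral terminal Fano variety of positive dimension, with a resolution $W$ such that $e(W)\le2$. Let $D$ be a $\mathbb Q$-Cartier Weil divisor on $F$.*

1. *If the class of $D$ has finite order prime to $p$, then $D\sim0$.*
2. *If $-K_F\sim_{\mathbb Q}rD$ for a positive integer $r$, then $r\le e(W)+1$.*

*Proof.* Run the MMP for $W$ over $F$. It ends with $\mu:Y\to F$ such that $K_Y$ is $\mu$-nef. Since $F$ is terminal, the negativity lemma shows that $\mu$ is small. By Proposition 3.1, $Y$ is good.

The divisor $D_Y=\mu^*D$ is integral. By vanishing, $R\mu_*\mathcal O(jD_Y)=\mathcal O(jD)$ for all $j$. Take a resolution $\pi:W'\to Y$ and put $L=\mathcal O(\lfloor\pi^*D_Y\rfloor)$. Since $Y$ has rational singularities, $R\pi_*L^j$ agrees with $\mathcal O(jD_Y)$ outside the negligible set $T_{D_Y}$. Hence $\chi(W',L^j)\equiv\chi(F,\mathcal O(jD))$.

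Applying (1) on $W'$ gives
$$\sum_{j=0}^{b}(-1)^j\binom bj\chi(F,\mathcal O(-jD))\equiv0\qquad\text{for every }b>e(W).\tag{8}$$
Also $\chi(\mathcal O_F)=1$, by vanishing.

(1) Take $b=p^2$ in (8). This gives $\chi(\mathcal O(-p^2D))\equiv1$. Higher cohomology vanishes, so the torsion class $-p^2D$ is effective, and hence trivial. Thus $D\sim0$.

(2) For $0<j<r$, the sheaf $\mathcal O(-jD)$ has no sections and no higher cohomology. If $r-1>e(W)$, then (8) with $b=r-1$ reads $1\equiv0$, which is false. $\square$

## 4. Proofs of Theorems A and B

**Lemma 4.1.** *Let $F$ be a geometrically integral $\mathbb Q$-factorial terminal Fano variety of Picard rank one over a field $K$, with a resolution $W$. Suppose that $K(F)$ splits a class $\beta\in\operatorname{Br}K$ of order $m$ prime to $p$. Then $e(W)\ge\min(m-1,3)$.*

*Proof.* Assume that $e(W)\le2$. The Hochschild–Serre spectral sequence for the smooth locus of $F$ gives an exact sequence
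$$0\to\operatorname{Cl}F\to(\operatorname{Cl}F_{\bar K})^{\operatorname{Gal}(\bar K/K)}\xrightarrow{\ \partial\ }\operatorname{Br}K\to\operatorname{Br}K(F).$$
Choose $H$ with $\partial H=\beta$, and let $\Lambda$ be the group generated by $H$ and $K_F$. We have $mH\in\operatorname{Cl}F$. The group $\operatorname{Cl}F$ has rank one, since $F$ is a $\mathbb Q$-factorial Fano variety of Picard rank one. So $\Lambda$ has rank one and consists of $\mathbb Q$-Cartier classes.

Choose a splitting field $K'$ of $\beta$ of degree $\operatorname{ind}\beta$, which is prime to $p$. By the same exact sequence over $K'$, every class in $\Lambda$ is represented by a divisor on $F_{K'}$. By Lemma 2.2, $e(W_{K'})\le e(W)\le2$.

Proposition 3.3(1) shows that the torsion subgroup of $\Lambda$ is a $p$-group. It is therefore killed by $\partial$. Choose a generator $D$ of $\Lambda$ modulo torsion such that $-K_F=rD$ modulo torsion, with $r>0$. Then $\partial D$ has order $m$, while $\partial K_F=0$. So $m$ divides $r$, and Proposition 3.3(2) gives $m\le r\le e(W)+1$. $\square$

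**Proposition 4.2.** *Let $W$ be smooth, projective and geometrically rationally connected. If $k(W)$ splits a class $\beta\in\operatorname{Br}k$ of order $m$ prime to $p$, then $e(W)\ge c(m)$.*

*Proof.* We use induction on $\dim W$. If $\dim W=0$, then $W=\operatorname{Spec}k$, so $m=1$ and $e(W)=0$.

Otherwise $W$ is birational to a Mori fibre space $Y\to Z$. Its generic fibre $F$ is a Fano variety over $K=k(Z)$ of the kind considered in Lemma 4.1. Choose smooth projective models $W'\to Z'$ of $Y\to Z$. Then $Z'$ is geometrically rationally connected, and $\dim Z'<\dim W$.

Let $m'$ be the order of $\beta_K$. The class $m'\beta$ has order $m/m'$ and is split by $k(Z')$. Lemma 2.2, the induction hypothesis and Lemma 4.1 give
$$e(W)\ge e(Z')+e(W'_\eta)\ge c(m/m')+\min(m'-1,3).$$
The right side is at least $c(m)$. This is clear for $m'=1$ and for $m'\ge4$. For $m'=2$ and $m'=3$ it follows from $c(2u)\le c(u)+1$ and $c(3u)\le c(u)+2$. $\square$

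*Proof of Theorem A.* Let $\alpha$ be the given class. Lemma 2.3 gives $\varepsilon(W)\ge q-1$. Proposition 4.2, applied to $q\alpha$, gives $e(W)\ge c(m)$. Add the two inequalities. $\square$

*Proof of Theorem B.* (1) After regrouping factors, write $n=qm$ with $q$ a power of $p$, $p\nmid m$ and $m\in\{1,2,3,6\}$. For these values $c(m)=\delta(m)$.

Let $Y\subset\mathrm{SB}(A)$ be the closure of the image of a rational self-map. Then $Y$ is geometrically integral and geometrically unirational, and $k(Y)$ splits $A$. Theorem A, applied to a resolution of $Y$, gives
$$\dim Y\ge q-1+\delta(m)=\delta(n).$$
This matches the upper bound.

(2) The symbol algebra $(s,t)_n$ over $\bar k(s,t)$ has period and index $n$. Apply (1).

(3) Consider the central extension
$$1\to\mu_n\to H_n\to(\mathbb Z/n)^2\to1.$$
By [BRV, §§3–4], $\operatorname{ed}H_n$ is at least the essential dimension of the gerbe of liftings of any $(\mathbb Z/n)^2$-torsor. Moreover, a $\mu_n$-gerbe with Brauer class $[A]$ has essential dimension $\operatorname{cd}A+1$. The Kummer torsor given by $s$ and $t$ over $\mathbb C(s,t)$ has obstruction class $\pm(s,t)_n$. So (1) gives $\operatorname{ed}H_n\ge\delta(n)+1$.

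For the upper bound, write $H_n=\prod H_{q_i}$. Let $V_i$ be a faithful irreducible representation of $H_{q_i}$, of dimension $q_i$. Consider the equivariant map
$$\bigoplus V_i\to\bigotimes V_i,\qquad(v_i)\mapsto\otimes\, v_i.$$
Its image has dimension $\delta(n)+1$. The image spans a faithful representation, so $H_n$ acts faithfully on it. $\square$

## 5. Proof of Theorem C

In this section the characteristic is arbitrary. The use of a valuation to detect a commuting factor goes back to Buhler and Reichstein [BuR].

**Proposition 5.1.** *Let $\ell$ be a prime, and suppose that $k$ contains a primitive $\ell$-th root of unity $\zeta$. Let $A$ be a central simple $k$-algebra of index prime to $\ell$. Put $K=k(s_1,t_1,\dots,s_r,t_r)$ and $B=\bigotimes_{i=1}^r(s_i,t_i)_\ell$. Then*
$$\operatorname{cd}(A_K\otimes B)\ge\operatorname{cd}A+r.$$

*Proof.* Put $X=\mathrm{SB}(A)$ and $U=(\mathbb Z/\ell)^r$. Let $\widetilde K=k(\sigma_i,\tau_i)$, where $\sigma_i^\ell=s_i$ and $\tau_i^\ell=t_i$. Its Galois group over $K$ is $\Gamma=U\times U$.

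Let $\mathbb P$ be the projective space with coordinates $x_u$ for $u\in U$. An element $w$ of the first factor of $\Gamma$ acts by $x_u\mapsto\zeta^{w\cdot u}x_u$. The second factor translates the indices. The twist of $\mathbb P$ by $\widetilde K/K$ is $\mathrm{SB}(B)$, up to replacing $B$ by its opposite, which has the same splitting fields. So the function field of $X_K\times\mathrm{SB}(B)$ is $L^\Gamma$, where
$$L=k(X)(\sigma,\tau,y),\qquad y_u=x_u/x_0\quad(u\ne0).$$

Let $d=\operatorname{cd}(A_K\otimes B)$. The variety $X_K\times\mathrm{SB}(B)$ has points over exactly the splitting fields of $A_K\otimes B$. So there is a field $K\subset M_0\subset L^\Gamma$, of transcendence degree $d$ over $K$, that splits both $A$ and $B$.

Put $M=M_0\widetilde K$. An $M_0$-point of $\mathrm{SB}(B)$ gives a $\Gamma$-equivariant point $(f_u)\in\mathbb P(M)$. Translations permute the coordinates transitively, so every $f_u$ is nonzero.

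Let $v_0$ be the lexicographic monomial valuation of $L$ in the variables $\sigma,\tau$. It is $\Gamma$-invariant, with value group $\mathbb Z^{2r}$ and residue field $k(X)(y)$. By equivariance, $v_0(f_{u+u'})-v_0(f_u)$ is independent of $u$. Since $u'$ has finite order, this difference is zero. So $f_u/f_0$ has a nonzero residue $h_u\in k(X)(y)$, on which $w$ acts by $\zeta^{w\cdot u}$.

Let $v_1$ be the lexicographic monomial valuation of $k(X)(y)$ in the variables $y$. The leading monomial of $h_u$ has the same character as $h_u$. Thus the homomorphism from the value group of $v_1$ to $U$ given by $v_1(y_u)\mapsto u$ sends $v_1(h_u)$ to $u$. The values $v_1(h_u)$ therefore generate a free abelian group of rank at least $r$.

Let $v$ be the composite of $v_0$ and $v_1$. Its residue field is $k(X)$. Since $M$ contains $\sigma_i$, $\tau_i$ and $f_u/f_0$, the group $v(M^\times)$ has rank at least $3r$. By Abhyankar's inequality, the residue field $\overline M\subset k(X)$ of $v|_M$ satisfies
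$$\operatorname{trdeg}_k\overline M\le(d+2r)-3r=d-r.$$
Since $X$ is proper and has an $M$-point, it has an $\overline M$-point. This gives a rational map $X\dashrightarrow X$ whose image has dimension at most $d-r$. $\square$

To prove Theorem C, start with a division algebra of degree $q$ over an extension of $\bar k$. Its canonical dimension is $q-1$, by Karpenko's theorem. Apply Proposition 5.1 once for each prime power $\ell^r$ exactly dividing $m$. This produces an algebra of degree $qm$ whose canonical dimension is at least $q-1+\Omega(m)$.

Taking $m=2^r$ or $3^r$ and a prime $q>m$ shows that the gap is unbounded. For $m=2$, the lower bound equals $\delta(2q)=q$. $\square$
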